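\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{defin}{Definition}
\newtheorem*{conj}{Conjecture}

\newcommand{\re}{\mathbb{R}}
\newcommand{\si}{\Sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\FR}{\mathrm{F}\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}

\title{On manifolds without stable minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
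We prove that a closed manifold of dimension $6$ or $7$ has a Riemannian metric with no closed embedded minimal hypersurface whose two-sided cover is stable, provided that its fundamental group fixes a point in every real tree on which it acts. In the other direction, if the group acts on a simplicial tree without a fixed point, then every metric has such a hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{stable hypersurface} is a smooth, closed, connected, embedded minimal hypersurface whose two-sided cover has non-negative second variation of area. Topology can force such hypersurfaces to exist, as it does in Haken $3$-manifolds \cite{FHS}. Curvature can exclude them, as positive Ricci curvature does. The problem is to decide which closed manifolds contain one for every metric. In dimension three the following answer was proposed in \cite{MPR}.

\begin{conj}[Meeks, P\'erez, Ros]
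A closed Riemannian $3$-manifold without stable hypersurfaces is a quotient of the $3$-sphere.
\end{conj}

Lima \cite{Li} disproved this with locally homogeneous metrics on non-Haken Seifert spaces, and asked what happens on non-Haken hyperbolic manifolds. His argument relies on a Killing field. Here we study the problem for arbitrary manifolds of dimension $6$ and $7$, and show that it is governed by the actions of the fundamental group on trees.

A group has \emph{property $\FR$} if each of its isometric actions on a real tree has a fixed point. It has Serre's \emph{property FA} if this holds for simplicial trees. Finite groups, Kazhdan groups \cite{HV}, mapping class groups of genus at least two \cite{CV}, and the groups of closed orientable irreducible non-Haken $3$-manifolds \cite{MS} all have property $\FR$. Our main result is the following.

\begin{thm}\label{main}
Let $M$ be a closed connected manifold of dimension $6$ or $7$. If $\pi_1(M)$ has property $\FR$, then $M$ has a Riemannian metric without stable hypersurfaces.
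\end{thm}

A fixed point hypothesis is necessary. The next result is a smooth version of arguments in \cite{FHS,Du1}, and may be known to experts.

\begin{thm}\label{conv}
Let $M$ be a closed connected manifold of dimension $3\le n\le 7$. If $\pi_1(M)$ does not have property FA, then every Riemannian metric on $M$ has a stable hypersurface.
\end{thm}

\begin{rem}
Properties FA and $\FR$ differ for finitely generated groups \cite{Mi}. For finitely presented groups, their equivalence is asked in \cite{Be} and asserted in the preprint \cite{Du2}. We do not rely on it, and our theorems say nothing about a group with FA but not $\FR$.
\end{rem}

\begin{cor}
\emph{(a)} For every $n\geq 6$, every finitely presented group with property $\FR$ is the fundamental group of a closed Riemannian $n$-manifold without stable hypersurfaces.

\emph{(b)} A closed orientable irreducible $3$-manifold $Y$ is non-Haken if and only if $Y\times S^3$ has a metric without stable hypersurfaces.
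\end{cor}

No local curvature condition can give Theorem \ref{main}, since Theorem \ref{conv} often applies to a finite cover of $M$. Instead we work in a region $N^4\times D^{n-4}\subset M$ with $\pi_1(N)=\pi_1(M)$. The metrics of Section \ref{example} force a stable hypersurface to be close to the product of a measured lamination of $N$ with a disc. They also force this lamination to satisfy finitely many linear inequalities, one for each of several sectors of the disc. Using the tree dual to the lamination, we choose the inequalities so that every lamination violates one of them.

The idea of summing second variations over a family of vector fields goes back to Lawson and Simons \cite{LS}; see also Elworthy and Rosenberg \cite{ER}. We prove Theorem \ref{main} in Section \ref{construction} and the other statements in Section \ref{last}, where we also discuss the following question.\\

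\noindent
{\bf Question}: Does Theorem \ref{main} hold in every dimension $n\geq 3$?

\section{Stable laminations}

We use the stable Bernstein theorem: a complete, connected, two-sided, stable minimal hypersurface immersed in $\re^n$, $3\le n\le7$, is a hyperplane. The cases we need are $n=4$, $6$ and $7$, due to Chodosh--Li \cite{CL}, Mazet \cite{Ma} and Hong--Li--Wang \cite{HLW}. The usual blow-up argument turns it into a \emph{curvature estimate}: an interior bound for the second fundamental form $A$ of stable hypersurfaces. The bound is independent of area, and uniform for metrics that are uniformly positive definite and bounded in $C^2$.

Let $(N,g)$ be a closed connected Riemannian $4$-manifold, and fix $d\in\{2,3\}$. Let $\Lambda$ be the bound given by the curvature estimate for metrics close to the product metric of $N\times\re^d$. We identify a codimension one lamination, equipped with a transverse measure of full support, with its varifold $V$. Let $\cS(g)$ be the set of such $V$ in $N$ that have mass one, have minimal leaves with $|A|\le\Lambda$, and satisfy
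\begin{equation}\label{stab}
\int\bigl(|A|^2+\ric(\nu,\nu)\bigr)\varphi^2\,dV\le\int|\nabla^{\top}\varphi|^2\,dV\qquad\text{for all }\varphi\in C^\infty(N).
\end{equation}

We recall some standard facts, see \cite[Appendix B]{CM} and \cite{Ba}. Locally the plaques are disjoint graphs with uniformly bounded derivatives. By the Harnack inequality, the tangent plane is a Lipschitz function on the support. For smoothly convergent metrics, measured minimal laminations with locally bounded curvature and mass subconverge to a measured minimal lamination, with smooth convergence of plaques. In particular $\cS(g)$ is compact.

A leaf of positive transverse measure is called \emph{atomic}, and this measure is its \emph{weight}. An atomic leaf $S$ has finite area, so it is closed. It is also a stable hypersurface. To see this, cut off $\varphi$ in \eqref{stab} by a function of $\dist(\cdot,S)/\delta$ and let $\delta\to0$; the leafwise gradient of the cutoff stays bounded by the Lipschitz property. We write $w(V)$ for the largest weight of a one-sided atomic leaf, and put $w(V)=0$ if there is none.

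For an arc $\gamma$, let $i(\gamma)$ be the number of intersections of $\gamma$ with the plaques, integrated against the transverse measure. In the universal cover $\widetilde N$, consider paths made of finitely many arcs transverse to the lamination, with endpoints off the atomic leaves. The infimum of $i$ over such paths is a pseudo-distance. Allowing arcs inside non-atomic leaves would not change it: pushing such an arc to distance $\delta e^{Cl}$ from the leaf, where $l$ is arclength, makes it transverse at arbitrarily small cost.

Take the metric quotient, insert for each lifted atomic leaf a segment whose length is its weight, and complete. The result is a real tree on which $\pi_1(N)$ acts, the \emph{dual tree} \cite{LP,Be}. The interiors of the inserted segments are disjoint and contain no branch points.

\subsection{Area integrands}

The area integrand $\ba$ of a metric on an $n$-manifold, $n\geq3$, is the square root of a positive definite quadratic form on $\Lambda^{n-1}T$. Every such form comes from a unique metric. Since $\Lambda^{n-1}T=T^*\otimes\Lambda^nT$, we write integrands as a function of a covector times a density.

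Let $L_Z$ denote the Lie derivative along $Z$. On a hyperplane $P$ we have $L_Z\ba=(\dv_PZ)\,\ba$. Consider an operator $\cL=\sum_kL_{Y_k}^2+L_Z$, with compactly supported vector fields. The first and second variations of area along their flows give
\begin{equation}\label{var}
\int_\si\cL\ba\geq0\qquad\text{for every stable hypersurface }\si .
\end{equation}
By the concavity of the geometric mean, for positive $R$ and $Q$,
\begin{equation}\label{concave}
\cL\sqrt{RQ}\le\frac12\Bigl(\frac{\cL R}{R}+\frac{\cL Q}{Q}\Bigr)\sqrt{RQ}.
\end{equation}

The next lemma is a simple form of a construction of Lawson and Michelsohn \cite{LM}.

\begin{lem}\label{convex}
Let $F$ be a Morse function on a compact $n$-manifold $W$, whose critical points are interior and have index at most $n-2$. Then $W$ has a metric such that $\tr_P\nabla^2F>0$ for every hyperplane $P\subset\ker dF$. If such a metric is given near a set $\{F\geq c\}$ without critical points, it can be kept on that set.
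\end{lem}

\begin{proof}
Choose a metric, extending the given one, for which the eigenvalues of $\nabla^2F$ at the critical points belong to $\{-1,n\}$. The inequality then holds near these points. Multiplying the metric by $e^{2\omega(F)}$ changes the trace to a positive multiple of $\tr_P\nabla^2F+(n-1)\omega'|\nabla F|^2$. Take $\omega=0$ on $[c,\infty)$, $\omega'\geq0$ everywhere, and $\omega'$ large on $(-\infty,c-\delta]$, for small $\delta$.
\end{proof}

By the maximum principle, such a metric has no closed minimal hypersurface. Moreover, for large $\lambda$ the field $X=\nabla e^{\lambda F}$ satisfies $\dv_PX>0$ for all hyperplanes $P$.

\subsection{Main example}\label{example}

Let $\vol$ be the Riemannian density of $(N,g)$, so that the area integrand of $g$ is $|\xi|\,\vol$, where $\xi\in T^*N$.

\begin{defin}
A \emph{test} on $(N,g)$ consists of positive functions $\rho,h$, a positive definite quadratic form $q$ on $T^*N$, and a vector field $X$, all smooth, with the following property. For $b=\sqrt{\rho\, q(\xi)}\,\vol$ and $\omega=\sqrt{\rho h}\,\vol$,
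\begin{equation}\label{test}
\frac12\Bigl(\frac1\rho+\frac{|\xi|^2}{q(\xi)}\Bigr)<1+\frac{L_Xb}{b},\qquad
\frac12\Bigl(\frac1\rho+\frac1h\Bigr)<1+\frac{L_X\omega}{\omega}.
\end{equation}
The \emph{cost} of $V\in\cS(g)$ in this test is $\frac12\int\bigl(\rho+q(\nu)\bigr)\,dV$.
\end{defin}

The set of tests is path connected. Indeed, $(c\rho,ch,cq,X/c)$ is a test for all $c\geq1$. For large $c$ we may deform its vector field linearly to zero, and we land in the convex set $\{\rho>1,\ h>1,\ q>|\xi|^2,\ X=0\}$. So any finitely many tests belong to a smooth family $(\rho,h,q,X)$, parametrized by $\theta\in S^{d-1}$, which equals the $i$-th test on a non-empty open set $O_i$.

Given this family, we define metrics on $N\times\re^d$. They depend on a small parameter $\delta$ and on large parameters $\lambda,T,K$, with $K$ chosen last. Let $(r,\theta)$ be polar coordinates for $y\in\re^d$, and put
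$$s=K(r-2),\qquad t=K(r-3).$$
Fix a smooth radial function $f$, equal to $r^2/2$ near $0$ and to $r$ for $r\geq1$, whose only critical point is $0$. Fix a positive density $\mu$, equal to $dy$ near $0$ and to $dr\,d\theta$ for $r\geq1$. For a covector $(\xi,\tau)$ on $N\times\re^d$ put
$$H=K^{-4}e^{\lambda f}|\tau|^2,\qquad Q_0=|\xi|^2+H,\qquad Q_1=q(\xi)+hH,\qquad u^2=H/Q_0 .$$
Thus $u\geq0$ vanishes exactly on the hyperplanes that contain the $\re^d$ directions.

Let $\sigma\geq0$ be smooth and supported in $(-\delta,\delta)$, with $\int\sigma=\int e^t\sigma=1$. Define
$$p_0=\sigma*(e^{-t}-1)_+,\qquad
p_1=\sigma*\Bigl((1-\delta)\min\{1,e^{-t}\}+\delta\min\{1,e^{-(t+T)/2}\}\Bigr).$$
Write $Dp=p''+p'$. Then $0<p_1\le1$, $|p_1'|\le p_1$ and $Dp_1\le0$. For some $\kappa=\kappa(\delta,T)>0$,
\begin{equation}\label{profile}
Dp_0=\sigma,\qquad Dp_1\le-(1-\delta)\sigma-\kappa p_1\quad\text{for }t\geq1-T.
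\end{equation}
On the support of $\sigma$ we have $p_0=O(\delta)$ and $p_1=1+O(\delta)$, uniformly in $T$. For $t\geq1$ we have $p_0=0$ and $p_1'\le-p_1/2$.

Fix a smooth non-decreasing function $\beta(s)$, equal to $0$ for $s\le-1$ and to $1$ for $s\geq1$. Put
$$\alpha_0=\begin{cases}e^{-Kf}-e^{-3K}\beta(s),&t\le-1,\\ e^{-3K}p_0(t),&t\geq-1,\end{cases}
\qquad\quad\alpha_1=e^{-3K}\beta(s)\,p_1(t).$$
These functions are smooth and non-negative, and they have no common zero. We let $\mathbf g_K$ be the metric with area integrand
\begin{equation}\label{metric}
\ba=\sqrt{(\alpha_0+\alpha_1\rho)(\alpha_0Q_0+\alpha_1Q_1)}\ \vol\,\mu .
\end{equation}

\section{The construction}\label{construction}

Theorem \ref{main} follows from two propositions. The first provides the tests, and the second applies them to the main example. We begin with three lemmas.

\begin{lem}\label{onesided}
Given a metric $g'$ on $N$ and $C>0$, there are metrics arbitrarily $C^0$-close to $g'$ with no one-sided stable hypersurface of area at most $C$.
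\end{lem}

\begin{proof}
A connected embedded multigraph over a connected hypersurface is either a single graph or a two-sided double cover. So, by the curvature estimate, one-sided stable hypersurfaces of bounded area subconverge with multiplicity one to a one-sided limit.

For a one-sided stable hypersurface, let $\lambda$ and $\lambda'$ be the lowest eigenvalues of the index form $I$ on functions and on normal sections. Then $\lambda'>\lambda\geq0$, since the first eigenvalue of the double cover is simple, with even eigenfunction. Such hypersurfaces are therefore isolated. Hence $g'$ has only finitely many of area at most $C$, say $S_1,\dots,S_k$.

Choose $\kappa_j\in(\lambda(S_j),\lambda'(S_j))$ and even functions $f_j\in C_c^\infty(\re)$ with $f_j''\le f_j''(0)=\kappa_j$. Multiply the area integrand of $g'$ by $e^{-\phi}$, where
$$\phi=\delta^2\sum_jf_j\bigl(\dist(\cdot,S_j)/\delta\bigr).$$
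As $\delta\to0$ the resulting metrics stay bounded in $C^2$ and tend to $g'$ in $C^1$. Written with respect to $g'$ and the weight $e^{-\phi}$, their stability inequality has the additional potential $\nabla^2\phi(\nu,\nu)$.

Suppose that, along a sequence $\delta\to0$, they have one-sided stable hypersurfaces $S^\delta$ of area at most $C$. A subsequence converges in $C^{1}$, with bounded curvature, to a one-sided $g'$-minimal hypersurface $S$. If $S$ is none of the $S_j$, it meets them in a null set. Then the additional potential tends to zero in $L^1$, so $S$ is stable, a contradiction. Say $S=S_1$.

Write $S^\delta$ as the graph of a normal section $v$ over $S_1$, and take the first variation obtained by scaling $v$. We have $xf_1'(x)\le\kappa_1x^2$. The other terms of $\phi$ have gradient $O(\delta)$, supported on a part of $S^\delta$ of area $o(1)$. Therefore
$$I(v,v)\le\kappa_1\|v\|_{L^2}^2+o(1)\|v\|_{H^1}^2+o(\delta)\|v\|_{L^2}.$$
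As $\kappa_1<\lambda'(S_1)$, we get $\|v\|_{H^1}=o(\delta)$. Thus the additional potential tends to $\kappa_1$ in $L^1$. The stability of $S^\delta$ now gives $\lambda(S_1)\geq\kappa_1$, a contradiction.
\end{proof}

\begin{lem}\label{loops}
Suppose $\pi_1(N)$ has property $\FR$. Given $V\in\cS(g)$ and $\ep>0$, there is a point $x_0$ off the atomic leaves with the following property. Let $\gamma$ be an immersed loop based at $x_0$ and transverse to $V$ at its ends. Then $\gamma$ is homotopic, keeping short initial and final segments fixed, to an immersed loop $\gamma'$ such that all arcs $C^2$-close to $\gamma'$ satisfy $i<2w(V)+\ep$.
\end{lem}

\begin{proof}
Take a fixed point in the dual tree. If it is interior to the segment of a lifted atomic leaf, then $\pi_1(N)$ preserves that lift. If moreover the leaf is two-sided in $N$, the whole segment is fixed. In all cases there is $\widetilde x_0\in\widetilde N$, off the atomic leaves, within distance $w(V)+\ep/4$ of a fixed point. Let $x_0$ be its projection.

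Every element of $\pi_1(N,x_0)$ is then represented by a path of transverse arcs with $i<2w(V)+\ep$. We may make it begin and end with short segments of $\gamma$, by running along them and back. On each transverse arc, $i$ is continuous under $C^1$ perturbations.

It remains to smooth the corners that lie on the lamination. Under dilation at such a corner, the plaques converge in $C^2$ to parallel hyperplanes, and the path converges to two rays transverse to them. Join the rays by an immersed arc on which the height has at most one critical point, which is non-degenerate, and scale back down. Near the corner, the new arc and its $C^2$ perturbations meet each plaque at most twice. The plaques involved have arbitrarily small measure, as the corner is not on an atomic leaf.
\end{proof}

\begin{lem}\label{isotopy}
Let $G_0,G_1$ be embedded wedges of circles in $N$, joined by a smooth isotopy that is stationary near the vertex. Then some diffeomorphism of $N$ carries $G_0$ to $G_1$ and multiplies $3$-dimensional volumes by at most $2$.
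\end{lem}

\begin{proof}
At each time take Fermi coordinates $(l,z)\in\re\times\re^3$ along the edges. Let $v(l)$ be the velocity of the isotopy. Let $\zeta(l)\geq0$ vanish near the vertex and equal $1$ on the support of $v$. With $R=(|z|^2+\delta^2)^{1/2}$, put
$$Y=\delta^{1/2}\bigl(R^{-1/2}v-C_1\zeta^2R^{-3/2}z\bigr).$$
Then $Y=v$ on the edges. The Euclidean derivative of $R^{-3/2}z$ is symmetric, with eigenvalues $R^{-3/2}$ times $1$, $1$, $0$ and $1-\frac32|z|^2/R^2$. Its trace on any hyperplane is thus at least $\frac12R^{-3/2}$. For large $C_1$ we obtain
$$\dv_PY\le\delta^{1/2}\bigl(-\zeta^2R^{-3/2}+C\zeta R^{-1/2}\bigr)\le C'\delta^{1/2}.$$
Cutting $Y$ off at a fixed distance from the edges adds $O(\delta^{1/2})$. For small $\delta$, the time-one map of this time-dependent field is the required diffeomorphism.
\end{proof}

\begin{prop}\label{tests}
If $\pi_1(N)$ has property $\FR$, then there are a metric $g$ on $N$ and finitely many tests such that every $V\in\cS(g)$ has cost less than $1/2$ in one of them.
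\end{prop}

\begin{proof}
Fix a metric $g'$. The constants denoted by $C$ depend only on $g'$ and on the choices made in the first step.\\

\noindent{\bf 1) A model.} Take a Morse function $F$ on $N$ with one local maximum, such that $0$ is a regular value and $U=\{F\geq0\}$ contains exactly the critical points of index $3$ and $4$. Apply Lemma \ref{convex} to $\{F\le c\}$, for small $c>0$. We get a metric $g_0$ on $N$ and a field $X_0$, a positive multiple of $\nabla F$, with $\dv_PX_0\geq1$ on $\{F\le c\}$ for all hyperplanes $P$. Hence also $\dv X_0\geq1$ there. Fix $C_0>1$ with $C_0+\dv_PX_0>1$ and $C_0+\dv X_0>1$ on all of $N$.

The set $U$ is a regular neighbourhood of a wedge of circles $G$, with vertex $o$. Choose coordinates $x$ centred at $o$ in which the edges are rays. Along each edge choose coordinates $(l,z)\in(0,l_0)\times\re^3$ which differ from $x$ by Euclidean motions near the two ends. This defines a flat metric near $G$. After an isotopy, $U$ is a small ball together with thin tubes $\{|z|\le r_0\}$, with rounded corners.

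Let $Z=-x$ on the ball and $Z=k(l)\partial_l-z$ on the tubes. Here $k=-l$ near $0$, $k=l_0-l$ near $l_0$, $-1\le k'\le1/4$, and $k$ has one zero in $(0,l_0)$. The field $Z$ points into $U$, and $\dv_PZ\le-1$ in the flat metric. On the tubes its flow is
$$\Phi_t(l,z)=(\phi_t(l),rz),\qquad r=e^{-t},\qquad r\le\phi_t'\le r^{-1/4}.$$

We extend $\Phi_t|_U$ to a diffeomorphism $\Pi_t$ of $N$. Let $\chi_0$ vanish on $U$, equal $1$ outside a collar of $U$, and satisfy $Z\chi_0\le0$. Define $\tau$ by $e^{-\tau}=r+(1-r)\chi_0$, and put $\Pi_t(x)=\Phi_{\tau(x)}(x)$. This is a diffeomorphism because $Z\tau\geq0$. It multiplies $3$-dimensional volumes by at most $Ce^{-\tau}(1+|d\tau|)\le C$, for every $t\geq0$.\\

\noindent{\bf 2) Moving the model.} Let $g'/2\le g\le2g'$, $V\in\cS(g)$ and $\ep>0$. Take $x_0$ from Lemma \ref{loops}. By a diffeomorphism isotopic to the identity, with derivative bounded by $C$, move $o$ to $x_0$ so that the edges are transverse to $V$ there. Then replace the edges by the loops of Lemma \ref{loops}. As $\dim N=4$, general position makes the new wedge embedded and the homotopy an isotopy.

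By Lemma \ref{isotopy}, we obtain a diffeomorphism $\Psi'$ that carries $G$ to the new wedge and multiplies $3$-dimensional volumes by at most $C$. Put $\Psi=\Psi'\circ\Pi_t$, with $t$ large, and $g_1=\Psi_*g_0$. Write the area integrand of $g_1$ as $\sqrt{q_1(\xi)}\,\vol$. If $g_0$ is multiplied at the outset by a large constant, independent of $g,V,\ep,t$, then $q_1\geq|\xi|^2$ on $N$. On $\Psi(U)$ the formula for $\Phi_t$ gives
\begin{equation}\label{pinch}
c'r^{-7/4}|\xi|\le\sqrt{q_1(\xi)}\le C'r^{-3}|\xi|,
\end{equation}
with $c',C'>0$ independent of $t$.\\

\noindent{\bf 3) The mass near the wedge.} We claim that, for large $t$,
\begin{equation}\label{mass}
\int_{\Psi(U)}\sqrt{q_1(\nu)}\,dV\le C\bigl(w(V)+\ep\bigr).
\end{equation}
Let $V'$ be the pullback of $V$ by $\Psi'$. We must bound the flat mass of $\Phi_{-t}(V')$ in $U$. Put $\Theta_r(x)=r^{-3}\|V'\|(B_{Cr}(x))$. This function is bounded. It tends to zero as $(x,r)\to(o,0)$, because $o$ is not on an atomic leaf of $V'$. So the contribution of the ball tends to zero.

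The contribution of a tube is at most the integral, over its image under $\Phi_t$, of
$$r^{-3}|dz_1\wedge dz_2\wedge dz_3|+r^{-2}\phi_{-t}'(l)\,d\|V'\| ,$$
where the first term is integrated over the leaves of $V'$. By the area formula, this term gives a constant times the average of $i$ over the arcs $\{z=\mathrm{const}\}$ with $|z|\le r_0r$. That average is less than $2w(V)+\ep$ for large $t$.

For the second term, note that $|(\log\phi_{-t}')'|\le C\int_0^te^{t'}dt'\le C/r$. Cutting the tube into pieces of length $r$, and enlarging the constant in $\Theta_r$ if needed, we bound this term by
$$C\int_0^{l_0}\phi_{-t}'(l)\,\Theta_r(l,0)\,dl=C\int_0^{l_0}\Theta_r(\phi_t(l),0)\,dl .$$
This tends to zero by dominated convergence, since $(\phi_t(l),0)\to o$ for all but one $l$. The claim follows.\\

\noindent{\bf 4) The test.} By \eqref{pinch} and $7/2>3$, for large $t$ there is a smooth function $J$ such that
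$$1\le J\le\min_{|\xi|=1}q_1(\xi)\ \text{ on }N,\qquad
\tfrac12\le J/\sqrt{q_1(\nu)}\le2\ \text{ on }\Psi(U)\cap\operatorname{supp}V .$$
Fix such a $t$. Let $\chi$ be a smooth non-decreasing function of $F_1=F\circ\Psi^{-1}$, equal to a small $\delta>0$ where $F_1\le0$ and to $C_0$ where $F_1\geq c$. With $X_1=\Psi_*X_0$, put
$$\rho=\chi J,\qquad q=\chi q_1/J,\qquad X=X_1/\chi .$$
Choose $h$ so that $\omega$ is a constant multiple of $\chi\,\vol_{g_1}$, with the constant so large that $h\geq\chi$.

Both left-hand sides in \eqref{test} are at most $1/\chi$. The integrand $b$ is $\chi$ times the area integrand of $g_1$. Computing in the metric $g_1$, on a hyperplane $P$,
$$\frac{L_Xb}{b}=\frac{\dv_PX_1+\langle X_1^{\perp},\nabla\log\chi\rangle}{\chi}\geq\frac{\dv_PX_1}{\chi},
\qquad\frac{L_X\omega}{\omega}=\frac{\dv X_1}{\chi}.$$
Since $\chi+\dv_PX_1>1$ and $\chi+\dv X_1>1$, we have a test. For small $\delta$, \eqref{mass} shows that the cost of $V$ is at most $C_*(w(V)+\ep)$, with $C_*$ independent of $g$, $V$ and $\ep$.

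Finally, use Lemma \ref{onesided} to choose $g$ with no one-sided stable hypersurface of area at most $4C_*$. Then $w(V)\le1/(4C_*)$ for all $V\in\cS(g)$, so each $V$ has cost less than $1/2$ in some test. Costs are continuous and $\cS(g)$ is compact, so finitely many tests suffice.
\end{proof}

\begin{prop}\label{zone}
Let $\mathbf g_K$ be built from the metric and the tests of Proposition \ref{tests}. There are $\delta,\lambda,T$ and $T_1>1$ such that the following holds for all large $K$. If a Riemannian manifold of dimension $4+d$ contains an isometric copy of $(N\times\{t\le T_1+2\},\mathbf g_K)$, then none of its stable hypersurfaces meets $N\times\{t<T_1+1\}$.
\end{prop}

\begin{proof}
We may assume there is at least one test. For each test we build an operator $\cL_i$ and apply \eqref{var}. We omit the factor $\vol$ when it plays no role.\\

\noindent{\bf 1) The operators.} Let $\psi_i(\theta)\geq0$ be smooth and supported in $O_i$, with $\int\psi_i\,d\theta=1$. Put $\eta=(\psi_i+\ep)^{1/2}$. Here $\ep>0$ is small, depending only on the family of tests and on $\beta$.

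Choose vector fields $Y_0,\dots,Y_d$ on $\re^d$ as follows. Near the origin, $Y_0=0$ and $Y_k=\partial/\partial y_k$. For $r\geq1$, $Y_0=\eta\,\partial_r$ and the others vanish. Finally, $\sum(Y_kf)^2>0$ away from the origin. Let $\varphi_k=-KY_kf+\dv_\mu Y_k$ be the divergence of $Y_k$ with respect to $e^{-Kf}\mu$, and put
$$\cL=\sum_k\bigl(L_{Y_k}^2-L_{\varphi_kY_k}\bigr).$$
Then $\cL(e^{-Kf}\mu)=0$. Using $L_{\varphi Y}H=\varphi L_YH-2\tau(Y)H(d\varphi,\tau)$, we find
$$\cL(He^{-Kf}\mu)=\sum_k\Bigl(L_{Y_k}^2H+\varphi_kL_{Y_k}H+2\tau(Y_k)H(d\varphi_k,\tau)\Bigr)e^{-Kf}\mu .$$
The sum, divided by $H$, is an affine function of $K$. Its slope is $-\lambda\sum(Y_kf)^2+O(1)$, uniformly in $\lambda$, and equals $-\lambda r^2-2$ near the origin. So we can fix $\lambda$ such that, for all $i$ and all large $K$,
\begin{equation}\label{supply}
\cL(He^{-Kf}\mu)\le-KHe^{-Kf}\mu\qquad\text{on }\{r\le3\}.
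\end{equation}
For $r\geq1$ we have $\cL=L_{\eta\partial_r}^2+KL_{\eta^2\partial_r}$. Hence, for $\alpha=\alpha(r)$,
\begin{equation}\label{radial}
\cL(\alpha E\mu)=\eta^2(\alpha''+K\alpha')E\mu\qquad\text{if }E\in\{1,\ \rho,\ |\xi|^2,\ q(\xi)\}.
\end{equation}
For $E\in\{H,hH\}$, the same formula holds with an error $O(|\alpha'|+K|\alpha|)H\mu$.

Let $\zeta_1(t)$ decrease from $1$ to $0$ on $[1,T_1]$, with first and second derivatives $O(1/T_1)$. Let $\zeta_2(t)\geq0$ be non-increasing, equal to $1$ for $t\le T_1$, and positive exactly for $t<T_1+1$. Define $\cL_i=\cL$ for $t\le-1$, and
$$\cL_i=K^2\bigl(L_{\eta\zeta_1\partial_t}^2+L_{\eta^2\zeta_2\partial_t}-L_{\eta^2\sigma X}\bigr)\qquad\text{for }t\geq-1 .$$

\noindent{\bf 2) Pointwise estimates.} We claim that, for some $c>0$ and all large $K$,
\begin{equation}\label{inner}
\frac{\cL_i\ba}{\ba}\le-cKu^2+K^2e^{-K}\eta^2e^sD\beta(s)\Bigl[\frac12\Bigl(\rho+\frac{q(\xi)}{Q_0}\Bigr)-1+O(e^{-K})\Bigr]
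\end{equation}
where $t\le1-T$, and that
\begin{equation}\label{outer}
\cL_i\ba<0\qquad\text{where }1-T\le t<T_1+1 .
\end{equation}

To prove \eqref{inner}, apply \eqref{concave} to the two factors of \eqref{metric}. Use \eqref{supply} for the term $e^{-Kf}$ of $\alpha_0$, and \eqref{radial} for $e^{-3K}\beta$ and $\alpha_1$. The errors in \eqref{radial} are at most $CKe^{-3K}H\mu\le CKe^{1-T}e^{-Kf}H\mu$, with $C$ independent of $T$ and $\delta$. We fix $T$ so large that \eqref{supply} absorbs them.

The main terms of \eqref{radial} are non-positive outside $\{|s|\le1\}$, since $Dp_1\le0$. On $\{|s|\le1\}$ we have $p_1=1$ and $e^{-3K}=e^{-K}e^se^{-Kf}$. There they give the last term of \eqref{inner}, up to $O(K^2e^{-K}u^2)$, which is absorbed as well.

Next suppose $1-T\le t\le1$, and put $\bb=\sqrt{\rho Q_1}\,\vol\,\mu$. Let $L^N_X$ be the Lie derivative along $X$ in the $N$ variables, with $y$ and $\tau$ frozen. Averaging the two inequalities \eqref{test} with weights $q(\xi)/Q_1$ and $hH/Q_1$ gives
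$$\mathcal D:=\frac12\Bigl(\frac1\rho+\frac{Q_0}{Q_1}\Bigr)-1-\frac{L_X^N\bb}{\bb}\le-c_1<0,$$
where $c_1$ depends only on the family of tests. The $y$-derivatives of $\eta^2\sigma X$ are $O(K)$, and $H$ carries the factor $K^{-4}$. Therefore $L_{\eta^2\sigma X}\ba=\eta^2\sigma L_X^N\ba+O(1/K)\ba$. By \eqref{concave}, \eqref{profile} and \eqref{radial},
$$\frac{\cL_i\ba}{K^2\eta^2\ba}\le\sigma\bigl(\mathcal D+O(\delta)\bigr)-c_2+O(1/K),$$
with $c_2>0$ independent of $K$. We fix $\delta$ so small that the first term is non-positive. This proves \eqref{outer} for $t\le1$.

For $t\geq1$ we have $\ba=e^{-3K}p_1\bb$. Also $L_{\zeta\partial_t}\bb=(\gamma\zeta'+O(\zeta/K))\bb$ for $\zeta=\zeta(t)\geq0$, where $\gamma\in[0,1]$ depends on the hyperplane. The derivatives of $\eta$ contribute only relative errors $O(1/K)$. On $[1,T_1]$ we get
$$\frac{\cL_i\ba}{K^2\eta^2\ba}=\frac{\zeta_1^2Dp_1+(1-\zeta_1^2)p_1'}{p_1}+O(1/T_1)+O(1/K),$$
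which is negative once $T_1$ is fixed large enough. For $t\geq T_1$ the same quotient is at most $\zeta_2(-\frac12+O(1/K))$. This completes the proof of \eqref{outer}.\\

\noindent{\bf 3) Stable hypersurfaces are almost products.} Suppose that for a sequence $K\to\infty$ there are stable hypersurfaces $\si=\si_K$ meeting $\{t<T_1+1\}$. Let $m_K$ be the area of $\si\cap\{|s|\le1\}$.

If $m_K=0$, then \eqref{var}, \eqref{inner} and \eqref{outer} show that $\si\subset\{t\le1-T\}$ and that $u=0$ on $\si$. Then $\partial/\partial y_1$ is tangent to the compact hypersurface $\si$, which is impossible. So $m_K>0$, and the same inequalities give
\begin{equation}\label{tilt}
\int_{\si\cap\{|s|\le3\}}u^2\,\ba\le CKe^{-K}m_K .
\end{equation}

The area of $\si\cap\{|s|\le2\}$ is at most $Cm_K$. Indeed, for $\zeta(s)$ supported in $[-3,3]$,
$$0=\int_\si L_{\zeta\partial_s}\ba=\int_\si\bigl(\zeta'(1+O(u^2))+O(|\zeta|)\bigr)\ba .$$
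It suffices to choose $\zeta$ so that, for a large $C$, the function $\zeta'-C|\zeta|$ is non-negative for $|s|\geq1$ and at least $1$ for $1\le|s|\le2$.

Around any point $y_0$ with $|s(y_0)|\le2$, use the coordinates $y'=K^2(y-y_0)$. After multiplication by constants, the metrics $\mathbf g_K$ converge smoothly to the product of $g$ and a flat metric. For these rescaled metrics, $\si$ has uniformly bounded curvature in $\{|s|\le2\}$.\\

\noindent{\bf 4) All sectors see the same lamination.} For a smooth quadratic form $q'$ on $T^*N$, put
$$\be(q')=e^{-Kr}\,q'(\xi)\,Q_0^{-1/2}\,\vol\,\mu .$$
On $\{|s|\le2\}$ this equals $(1+O(e^{-K}))\,(q'(\xi)/Q_0)\,\ba$. For a function $\psi(s,\theta)$ supported in $\{|s|\le3/2\}$, write $[\psi]=\int\psi\,e^{-s}ds\,d\theta$. Norms are taken in the coordinates $(s,\theta)$.

Suppose $[\psi]=0$. Since $S^{d-1}$ is connected, $\psi$ is the divergence, with respect to $e^{-s}ds\,d\theta$, of a field $Z$ supported in $\{|s|<2\}$, with $\|Z\|_{C^1}\le C\|\psi\|_{C^1}$. Then
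$$L_Z\be(q')=\psi\,\be(q')+O(K\|Z\|_{C^1}u^2)\,\ba .$$
On the other hand, $\int_\si L_Z\be(q')$ is the first variation of $\int_\si\be(q')$ along $Z$. In the rescaled metric, it is the integral of the normal component of $Z$ against a function bounded by $C(1+|A|)$. That normal component is $O(K^2\|Z\|_{C^0}u)$. By \eqref{tilt} and the Cauchy--Schwarz inequality,
\begin{equation}\label{same}
\Bigl|\int_\si\psi\,\be(q')\Bigr|\le Ce^{-K/3}\|\psi\|_{C^1}\,m_K\qquad\text{if }[\psi]=0 .
\end{equation}

Fix $\psi_*\geq0$, positive on $\{|s|\le1\}$, with $[\psi_*]=1$. By \eqref{tilt}, the number $M_K=\int_\si\psi_*\,\be(|\xi|^2)$ is comparable to $m_K$. In particular $m_K\le C_2M_K$ for large $K$, with $C_2$ depending only on $\psi_*$. Along a subsequence, the limit
$$\ell(q')=\lim M_K^{-1}\int_\si\psi_*\,\be(q')$$
exists for all $q'$. By \eqref{same}, the limit is unchanged if $\psi_*$ is replaced by any functions $\psi_K$ with $[\psi_K]=1$ whose $C^1$ norms grow polynomially in $K$.

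Apply this to bump functions of $y'$, around a point $y_0$ with $s(y_0)=0$. Together with \eqref{tilt}, it shows that suitable multiples of $\si_K$ have locally bounded mass in $N\times\re^d$ and subconverge to a non-zero measured minimal lamination, on which $u=0$. This limit is therefore $V\times\re^d$, with $V$ of mass one and
$$\ell(q')=\int q'(\nu)\,dV .$$
The stability inequality passes to the limit. Cutting off at large $|y'|$ gives \eqref{stab}. Thus $V\in\cS(g)$.

Finally, combine \eqref{var}, \eqref{inner} and \eqref{outer}, divide by $K^2e^{-K}M_K$, and let $K\to\infty$. We have $\eta^2=\psi_i+\ep$ and $[\psi_ie^sD\beta]=\int D\beta\,ds=1$. So the data $\rho,q$ of the $i$-th test satisfy
$$0\le\frac12\int\bigl(\rho+q(\nu)\bigr)\,dV-1+C\ep ,$$
where $C$ depends only on the family of tests, $\beta$ and $\psi_*$. We take $\ep\le1/(2C)$ in the first step. Then $V$ has cost at least $1/2$ in every test, contradicting Proposition \ref{tests}.
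\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=\dim M$ and $d=n-4$. Take a handle decomposition of $M$, and let $M_2$ be the union of the handles of index at most $2$. Then $M_2=W\times D^{d-1}$, where $W$ is a $5$-manifold built from handles of the same indices. This is clear for the union $W_1\times D^{d-1}$ of the $0$- and $1$-handles. The attaching circles of the $2$-handles can be isotoped into $\partial W_1\times\{0\}$ by general position. Their framings then reduce, because $\pi_1O(3)\to\pi_1O(n-2)$ is onto.

Put $N=\partial W$. The manifold $W$ is obtained from a collar of $N$ by attaching handles of index at least $3$. Hence $M$ is obtained from $N\times D^d$ by attaching handles of index at least $3$. In particular $N$ is connected and $\pi_1(N)=\pi_1(M)$.

Give a neighbourhood of $N\times D^d=N\times\{t\le T_1+2\}$ the metric of Proposition \ref{zone}. Let $M'$ be the complement of $N\times\{t<T_1+1\}$. The function $-t$ extends to a Morse function $F$ on $M'$, smaller than $-T_1-2$ outside $N\times D^d$, whose critical points have index at most $n-3$.

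For $t\geq1$ and large $K$, the field $\partial_t$ is normal to the level sets of $t$, and $L_{\partial_t}\ba<0$. So $F$ satisfies the inequality of Lemma \ref{convex} on $\{T_1+1\le t\le T_1+2\}$. Extend the metric over $M'$ by that lemma. By Proposition \ref{zone}, a stable hypersurface of $M$ would lie in $M'$. But $M'$ contains no closed minimal hypersurface.
\end{proof}

\section{Further discussion}\label{last}

We now prove Theorem \ref{conv} and the Corollary, and return to the question of the Introduction.

\begin{proof}[Proof of Theorem \ref{conv}]
By \cite[I.6.1]{Se}, the group $\Gamma=\pi_1(M)$ maps onto $\mathbb Z$ or is a non-trivial amalgam. Let $\mathcal T$ be the corresponding line or Bass--Serre tree. For an equivariant measurable map $v$ from $\widetilde M$ to the vertices of $\mathcal T$, and an edge $e$, let $E_e$ be the preimage of one side of $e$. The sum of the perimeter measures of the sets $E_e$ descends to $M$. Call its total mass the energy of $v$. Maps that are constant on a polyhedral fundamental domain have finite energy.\\

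\noindent{\bf 1) A minimizer exists.} Take a minimizing sequence, and a large smooth connected compact domain $\Omega\subset\widetilde M$. Summing the relative isoperimetric inequality over the edges bounds $\int_\Omega\int_\Omega\dist(v(x),v(y))$. So $v$ is at bounded $L^1(\Omega)$ distance from some vertex, which each generator of $\Gamma$ moves a bounded distance.

For the line, we may translate this vertex to a base vertex $o$. For the amalgam, it stays at bounded distance from $o$. Indeed, elements of the two factors outside the edge group have their fixed sets on opposite sides of the base edge.

Let $E_e$ correspond to the side not containing $o$. Along a subsequence, all the sets $E_e$ converge almost everywhere. By Fatou's lemma, almost every point lies in finitely many of the limits. The corresponding edges form a path from $o$, whose endpoint defines an equivariant map $v$. It minimizes the energy by lower semicontinuity.\\

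\noindent{\bf 2) Each $E_e$ locally minimizes perimeter.} Let $E'$ minimize perimeter among the sets equal to $E_e$ outside a small ball. In that ball, project $v$ to the chosen side of $e$ on $E'$, and to the other side elsewhere. Extend equivariantly.

For any other edge, the preimage $E$ of its side not containing $e$ is replaced by $E\cap E'$ or by $E\setminus E'$. This does not increase its perimeter, by the minimality of $E'$ and the submodularity of perimeter. Since $v$ is minimizing, $E_e$ has no more perimeter than $E'$.\\

\noindent{\bf 3) Stability.} As $n\le7$, the boundaries $\partial E_e$ are smooth \cite{Si}. They form a locally finite family by monotonicity. Their components are disjoint or equal, by the maximum principle. They are not all empty, since $\Gamma$ fixes no vertex. So they project to a closed embedded minimal hypersurface.

Let $\si$ be a component. Across its lifts, $v$ jumps between vertices at some distance $k>0$. If $\si$ is two-sided, moving it changes the energy by $k$ times the change of area, so it is stable.

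If $\si$ is one-sided, an element of $\Gamma$ exchanges the two vertices. There are no inversions, so their midpoint is a vertex. Assign this midpoint to the tube of radius $\ep\varphi$ about the lift, where $\varphi>0$ is any smooth function on $\si$. This replaces $k$ times the area of $\si$ by $k/2$ times the area of the boundary of the tube. Hence the second variation of the two-sided cover is non-negative on its first eigenfunction.
\end{proof}

\begin{proof}[Proof of the Corollary]
(a) Every finitely presented group is the fundamental group of closed manifolds of dimensions $6$ and $7$, so Theorem \ref{main} covers these two cases. For $n\geq8$, take the product of a $6$-dimensional example with the round $S^{n-6}$.

On the two-sided cover of a stable hypersurface $\si$, the Jacobi fields form a space of dimension at most one. So the rotation fields tangent to $\si$ form a subalgebra of codimension at most one in the compact semisimple algebra $\mathfrak{so}(n-5)$. Such a subalgebra is the whole algebra. Thus $\si=\si'\times S^{n-6}$ with $\si'$ stable, which is impossible.

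(b) If $Y$ is Haken, then $\pi_1(Y)$ does not have property FA, and Theorem \ref{conv} applies. If $Y$ is non-Haken, then $\pi_1(Y)$ has property $\FR$ by Morgan and Shalen \cite{MS}, and Theorem \ref{main} applies.
\end{proof}

The two bounds on the dimension in Theorem \ref{main} have different origins. The upper bound enters only through the curvature estimate in Proposition \ref{zone}. The lower bound comes from the construction, which uses four dimensions to realize the group and two more to give each test its own sector. Part (b) of the Corollary settles the problem of Meeks, P\'erez, Ros and Lima for orientable irreducible $3$-manifolds only after multiplication by $S^3$. Our method does not remove that factor.\\

\noindent
{\bf Question}: Does Theorem \ref{main} hold in every dimension $n\geq3$? In particular, does every closed orientable irreducible non-Haken $3$-manifold have a metric without stable hypersurfaces?

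\end{document}
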